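\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[The scaling relation in almost every direction]{The relation between scaling exponents in first-passage percolation, without assuming that the exponents exist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chatterjee, and then Auffinger and Damron, proved the relation $\chi=2\xi-1$ for first-passage percolation on $\Z^d$ under unverified hypotheses, among them exponential concentration at the scale given by the variance exponent. We work with directional exponents defined as upper limits, which always exist. Assuming only standard conditions on the weights, we prove $\chi\le 2\xi-1$ in almost every direction, and $\chi=2\xi-1$ in almost every direction in which the limit shape is curved. We also prove that the global concentration exponent always equals the upper exponent of the standard deviation. In the plane, point-to-point geodesics have $\xi\ge 3/5$ in almost every direction.
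\end{abstract}

\maketitle

\section{Introduction}

Give the nearest-neighbor edges of $\Z^d$, $d\ge2$, nonnegative i.i.d.\ weights $(\tau_e)$ with law $\mu$. The passage time $\tau(\pi)$ of a path $\pi$ is the sum of its weights. For $x\in\R^d$ let $[x]$ be the vertex with $x\in[x]+[0,1)^d$, and let $\tau(x,y)$ be the least passage time of a path from $[x]$ to $[y]$. A self-avoiding path that attains it is a \emph{geodesic}. Write $r$ for the infimum of the support of $\mu$ and $p_c(d)$ for the bond percolation threshold. Our only standing assumption is
\begin{equation}\label{ass}
\mu(\{r\})<p_c(d)\qquad\text{and}\qquad \E e^{\lambda\tau_e}<\infty\ \text{ for some }\lambda>0 .
\end{equation}
Then geodesics exist, and $g(x)=\lim_n \E\tau(0,nx)/n$ is a norm, whose unit ball is the \emph{limit shape}. See \cite{ADH} for background.

One expects $\tau(0,x)$ to fluctuate on a scale $|x|^\chi$, and its geodesics to wander a distance $|x|^\xi$ from the segment $[0,x]$, where
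\begin{equation}\label{KPZ}
\chi=2\xi-1 .
\end{equation}
Newman and Piza \cite{NP} proved a version of $\chi\ge2\xi-1$ in directions of curvature, with $\chi$ an exponent that controls the fluctuations in all directions at once. Chatterjee \cite{Cha} introduced upper exponents $\chi_a,\xi_a$, defined by exponential moments, and lower exponents $\chi_b,\xi_b$, defined by the variance and the mean wandering. He proved \eqref{KPZ} if $\chi_a=\chi_b$ and $\xi_a=\xi_b$. Auffinger and Damron \cite{AD} removed his restriction to nearly Gamma laws. Their main theorem states that
\begin{equation}\label{ADthm}
\chi_a=\chi_b>0\quad\Longrightarrow\quad \chi_b\le 2\xi_a-1 .
\end{equation}
The equality $\chi_a=\chi_b$ says that the fluctuation exponent is independent of the moment, of the direction, and of the sequence of scales. It has not been verified for any law satisfying \eqref{ass}.

The aim of this paper is to do without such hypotheses. We show that the conclusion of \eqref{ADthm} always holds, and that it holds separately in almost every direction. In almost every direction of curvature we obtain equality. Section~\ref{ext} explains what still separates this from the full conjecture.

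We end with the closest work since \cite{AD}. The conditional relation was extended to directed polymers in \cite{AD13}, and random and nonrandom fluctuations were compared in \cite{ADH15}. For isotropic models, Alexander \cite{Ale20} derived sharp wandering bounds from an assumed concentration inequality. Basu, Sidoravicius and Sly \cite{BSS23} obtained concentration at the scale of the standard deviation, and the scaling relation up to constants, for rotationally invariant planar models. Armstrong and Bou-Rabee \cite{AB1} used a related induction on scales to bound the variance by $|x|^{1-\varepsilon}$ in rotationally invariant models of any dimension. They report the same bound on the lattice under a nondegenerate $C^{2,\alpha}$ condition on $g$ \cite{AB2}. Rotational invariance makes the limit shape round and all directions alike. Neither property is available on $\Z^d$, and our task is to replace them.

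\subsection{Outline of the paper}
Section~\ref{res} contains the main theorems and a sketch of their proofs. Section~\ref{ext} treats general curvature exponents and gives numerical lower bounds. All proofs are in Section~\ref{proofs}.

\section{Results}\label{res}

Let $D(0,x)$ be the largest Euclidean distance from the segment $[0,x]$ of a vertex on a geodesic from $0$ to $x$. Write $\|\cdot\|_q$ for the $L^q$ norm and $\|X\|_\psi=\inf\{\lambda>0:\E e^{|X|/\lambda}\le2\}$. For a unit vector $u$ and $1\le q<\infty$, put
\[
\chi_q^u=\limsup_{n\to\infty}\frac{\log(1+\|\tau(0,nu)-\E\tau(0,nu)\|_q)}{\log n},\qquad
\xi_q^u=\limsup_{n\to\infty}\frac{\log(1+\|D(0,nu)\|_q)}{\log n}.
\]
Define $\chi_a^u$ and $\xi_a^u$ in the same way with $\|\cdot\|_\psi$, so that $\chi_1^u\le\chi_q^u\le\chi_a^u$ and $\xi_1^u\le\xi_q^u\le\xi_a^u$. Chatterjee's $\chi_a$ and $\xi_a$ are the corresponding upper limits over all $|x|\to\infty$, and $\chi_b$ is the lower limit of $\log\Var\tau(0,x)/(2\log|x|)$. ``Almost every'' refers to surface measure on the unit sphere.

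\begin{theorem}\label{T1}
For almost every $u$ and all $1\le q<\infty$,
\[
\chi_q^u\le 2\xi_a^u-1 .
\]
If $\chi_q^u>0$ or $d\le3$, then moreover $\chi_q^u\le2\xi_q^u-1$.
\end{theorem}

\begin{remark}
Since $\chi_b\le\chi_2^u$ and $\xi_a^u\le\xi_a$, we always have $\chi_b\le2\xi_a-1$. This contains \cite[Theorem 2.1]{AD}. Indeed the hypotheses there imply \eqref{ass}, because $\tau(0,e_1)$ dominates the minimum of $2d$ weights.
\end{remark}

Let $\mathcal P=\{p\in\R^d: p\cdot y\le g(y)\text{ for all }y\}$, and say that $p\in\mathcal P$ \emph{supports} $x$ if $p\cdot x=g(x)$. Call $u$ a \emph{direction of curvature} if, for some $p$ supporting $u$ and some $c>0$, we have $g(u+z)-g(u)\ge c|z|^2$ for all small $z\in p^\perp$.

\begin{theorem}\label{T2}
For every direction of curvature $u$ outside a null set, the exponents $\chi_q^u$, $1\le q<\infty$, and $\chi_a^u$ have a common value $\chi^u$, and
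\[
\chi^u=2\xi_a^u-1 .
\]
If $\chi^u>0$ or $d\le3$, then also $\xi_q^u=\xi_a^u$ for all $1\le q<\infty$.
\end{theorem}

The last theorem makes no assumption on the limit shape. Its second part is Chatterjee's relation with no hypothesis on exponential moments of $\tau(0,x)$ or $D(0,x)$.

\begin{theorem}\label{T3}
One has
\[
\chi_a=\limsup_{|x|\to\infty}\frac{\log(1+\Var\tau(0,x))}{2\log|x|}.
\]
Suppose that $\Var\tau(0,x)=|x|^{2\chi+o(1)}$ and $\E D(0,x)=|x|^{\xi+o(1)}$ as $|x|\to\infty$, for some $\chi,\xi\ge0$. If $\chi>0$ or $d\le3$, then $\chi=2\xi-1$.
\end{theorem}

\subsection{Sketch of the proofs}
Both halves of the argument concern
\begin{equation}\label{Adef}
A(y)=\E(\tau(0,y)-g(y))^+\qquad\text{and}\qquad \gamma^u=\limsup_{n\to\infty}\frac{\log(1+A(nu))}{\log n},
\end{equation}
which measure random and nonrandom fluctuations together.

Let $\alpha>\gamma^u$. For almost every $u$, Lebesgue's density theorem shows that most directions $v$ near $u$ satisfy $A(mv)\le Mm^\alpha$ for all $m$, with one constant $M$. Every vector pointing near $u$ is then a sum of two vectors in such directions. Hence a path can move sideways by $W$ over a length $m$ at a cost of order $m^\alpha+W^2/m$, which for the best $m$ is $W^{2\alpha/(1+\alpha)}$. Take $W$ slightly larger than $n^\xi$. Rerouting a geodesic from one cylinder to the endpoints of a disjoint one bounds the random fluctuations by this cost. Rerouting a geodesic of length $2n$ through the midpoint bounds the nonrandom ones. Thus $\gamma\le2\xi\gamma/(1+\gamma)$, so $\gamma=0$ or $\gamma\le2\xi-1$. No lower bound on the variance is needed. The two cylinders come from Licea, Newman and Piza \cite{LNP} and were used in \cite{Wut,Joh,AD}.

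For the converse, suppose the mean absolute deviation is $O(n^\alpha)$ in most directions near $u$. We take an almost shortest vector $x$ for which $A(x)$ exceeds the desired bound $Q$, and measure distances in the norm with unit ball
\[
B=\{z:\ g(x+z)+g(x-z)\le2g(x)+Q\}.
\]
This set, an analogue of a Macbeath region in convex geometry, adapts to the limit shape. At the scale of $B$, passage times are nearly deterministic. Cutting a long geodesic into pieces then gives $A(x)\le Q/2$, a contradiction. The same cutting gives exponential tails for the passage time and the wandering. The use of pieces, the BK inequality and Carath\'eodory's theorem is Alexander's method \cite{Ale97}. Combining it with chaining and an induction on scales is in the spirit of \cite{BSS23,AB1}.

\section{Extensions}\label{ext}

Fix a unit vector $u$, a vector $p$ supporting it, and $\kappa>1$. Following \cite[Definition 3.1]{AD}, consider the conditions
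\begin{align}
g(u+z)-g(u)&\le C|z|^\kappa\quad\text{for all small }z\in p^\perp,\label{U}\\
g(u+z)-g(u)&\ge c|z|^\kappa\quad\text{for all small }z\in p^\perp.\label{L}
\end{align}

\begin{theorem}\label{T4}
There is a set $\mathcal U$ of directions, of full measure, such that the following holds for all $u\in\mathcal U$, $\kappa>1$ and $1\le q<\infty$.
\begin{enumerate}
\item If \eqref{U} holds, then $\xi_a^u\ge1-1/\kappa$ and $\chi_q^u\le(\kappa\xi_q^u-\kappa+1)^+$.
\item If \eqref{U} and \eqref{L} hold, then $\chi_q^u=\chi_a^u=:\chi^u$ and
\begin{equation}\label{kapparel}
\chi^u=\kappa\xi_a^u-(\kappa-1).
\end{equation}
If $\chi^u>0$, then $\xi_q^u=\xi_a^u$. Finally, for $\chi^u<\alpha<1$ and $\xi'=(\alpha+\kappa-1)/\kappa$,
\begin{equation}\label{dirAlex}
|\E\tau(0,y)-g(y)|=O(n^\alpha)\qquad\text{uniformly over }|y-nu|=O(n^{\xi'}).
\end{equation}
\end{enumerate}
\end{theorem}

Relation \eqref{kapparel} was proposed in \cite{AD}, conditionally on the agreement of upper and lower exponents and on a directional form of Alexander's approximation theorem, posed there as Question 3.1. Since $\xi'>\xi_a^u$, estimate \eqref{dirAlex} answers that question in the directions covered by (2).

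\begin{cor}\label{C1}
For almost every $u$, we have $\xi_1^u\ge3/5$ if $d=2$ and $\xi_1^u\ge1/(d-1)$ if $d\ge3$. If $d=2$, then also $\limsup_{|x|\to\infty}\log\Var\tau(0,x)/\log|x|\ge2/5$.
\end{cor}

For point-to-point geodesics the earlier bound is $1/(d+1)$ \cite{LNP,DEP}; the value $3/5$ in \cite{LNP} is for a different exponent. For the variance, \cite{NP} gives the power $1/4$ in directions of curvature. Note that the bound $1/(d+1)$ holds in every direction, and that our bounds concern upper limits only.

\begin{remark}
We do not prove the full conjecture. First, the upper limits are not shown to be limits or to be independent of $u$. Second, directions of curvature exist, and are expected to fill the sphere for continuous $\mu$, but they are not known to have positive measure. Strict convexity, recently announced for planar exponential weights \cite{OAI}, does not by itself give this. Some information on the shape is unavoidable: by Theorem~\ref{T4}(1), almost every direction inside a flat face would have $\xi_a^u\ge1$, and \eqref{KPZ} would fail there. Third, if $d\ge4$ and the fluctuation exponent is $0$, we obtain the lower bound $1/2$ for $\xi_a^u$ but not for $\xi_q^u$.
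\end{remark}

\section{Proofs of the theorems}\label{proofs}

\subsection{Preliminary lemmas}
Constants $c,C>0$ may change from line to line. They depend on $d$, $\mu$ and parameters that have been fixed, but never on a length scale. We use the following known results.
\begin{enumerate}
\item[(F1)] \cite[Proposition 5.8]{Kes86} If i.i.d.\ nonnegative weights vanish with probability less than $p_c(d)$, then the probability that some self-avoiding path from $0$ with at least $\ell$ edges has weight less than $c\ell$ is at most $Ce^{-c\ell}$.
\item[(F2)] \cite{Kes93,Ale97} For $v\in\Z^d$, we have $\Var\tau(0,v)\le C|v|$ and $0\le\E\tau(0,v)-g(v)\le C|v|^{1/2}\log(2+|v|)$.
\item[(F3)] (BK inequality \cite{BK,AGH}.) Suppose each of the events $F_1,\dots,F_k$ asserts that some path $\pi$ in a given family of finite paths has $\tau(\pi)$ below a given threshold, which may depend on $\pi$. The probability that they all occur with edge-disjoint paths is at most $\prod_i\PP(F_i)$.
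\end{enumerate}
By (F2), $A(y)\le C(1+|y|)^{2/3}$ and $\gamma^u\le1/2$. We also use the bound $\|\max_{i\le N}|X_i|\|_\psi\le C\log(1+N)\max_i\|X_i\|_\psi$.

Comparison with a shortest lattice path gives $\|\tau(x,y)\|_\psi\le C(1+|x-y|)$. So rounding an endpoint, or translating both endpoints by a vector outside $\Z^d$, changes the means and norms below by at most a constant. The same comparison, with Chernoff's bound and (F1), gives $R$ such that for $\ell\ge1$,
\begin{equation}\label{length}
\PP(\text{a geodesic from $0$ to some $y$ with $|y|\le\ell$ has more than $R\ell$ edges})\le Ce^{-c\ell}.
\end{equation}
Fix $\eta_0>0$ with $\PP(\tau_e\le r+2\eta_0)<p_c(d)$, and call $e$ \emph{heavy} if $\tau_e>r+2\eta_0$. Applying (F1) to the indicators of heavy edges gives
\begin{equation}\label{heavy}
\PP(\text{every geodesic from $0$ to $y$ has at least $c|y|$ heavy edges})\to1\quad\text{as }|y|\to\infty .
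\end{equation}
In particular, $g(y)\ge(r+2c_1)|y|_1$ for some $c_1>0$.

For $p\in\mathcal P$, which will be clear from the context, define
\[
Y(x,y)=\tau(x,y)-p\cdot(y-x),\qquad a(y)=\E Y(0,y)^+,\qquad \rho_p(y)=g(y)-p\cdot y .
\]
The function $Y$ obeys the triangle inequality and is additive along geodesics. The function $\rho_p$ is nonnegative, subadditive and positively homogeneous. Since $\E Y(0,y)\ge-C$,
\begin{equation}\label{basic}
a(y)\le A(y)+\rho_p(y),\qquad a(y+y')\le a(y)+a(y')+C,\qquad \E Y(0,y)^-\le a(y)+C .
\end{equation}
Our first lemma turns a bound on $a$ into an exponential upper tail.

\begin{lem}\label{tail}
Let $0<\alpha<1$ and $C_1>0$. There is $C=C(\alpha,C_1,d,\mu)$ with the following property. If $p\in\mathcal P$, $b\ge|y|^\alpha$ and $a(ty)\le bt^\alpha+C_1$ for all $0<t\le1$, then $\|Y(x,x+y)^+\|_\psi\le C(b+1)$ for all $x$.
\end{lem}

\begin{proof}
Define $Y^*(x,x')\ge Y(x,x')$ by allowing only paths within distance $R_1(1+|x-x'|)$ of $x$, where $R_1\ge2$ is a large constant. Then $U(y):=\sup_x\|Y^*(x,x+y)^+\|_\psi\le C(1+|y|)$. By \eqref{length} and Cauchy--Schwarz, $\E(Y^*-Y)\le C$.

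Let $k\ge2$ be an integer with $k\le|y|$. Put $x_i=x+iy/k$ and $X_i=Y^*(x_i,x_{i+1})^+$ for $0\le i<k$. The ball used for $X_i$ lies in the ball used for $Y^*(x,x+y)$, so $Y^*(x,x+y)^+\le\sum_iX_i$. The $X_i$ with $i$ in one residue class modulo $L=\lfloor4R_1\rfloor+1$ use disjoint balls, so they are independent. Let $\bar a=a(y/k)+C$ be a bound for all $\E X_i$, and put $\lambda=8\max\{U(y/k),k^2\bar a\}$. Using $e^s-1\le se^s$ and $se^{2s}\le e^{3s}$,
\[
\E e^{X_i/\lambda}-1\le(\E X_i/\lambda)^{1/2}(\E e^{3X_i/\lambda})^{1/2}\le(2\bar a/\lambda)^{1/2}\le\frac1{2k}.
\]
So the sum over each class has $\psi$-norm at most $\lambda$, and
\begin{equation}\label{rec}
U(y)\le8L\max\{U(y/k),\,k^2(a(y/k)+C)\}\qquad\text{whenever }|y|\ge k.
\end{equation}

Fix $k$ with $k^\alpha\ge8L$. We may assume $|y|\ge1$. Let $J$ be the largest integer with $|y|\ge k^J$. For $j\le J$ we have $bk^{-j\alpha}\ge1$, so $a(y/k^j)+C\le Cbk^{-j\alpha}$. Also $U(y/k^J)\le Cbk^{-J\alpha}$. Downward induction with \eqref{rec} gives $U(y/k^j)\le C'bk^{-j\alpha}$ for all $j\le J$, with one constant $C'$. Take $j=0$.
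\end{proof}

The next lemma is a form of an inequality of Wehr and Aizenman \cite{WA}; see also \cite{NP,LNP}.

\begin{lem}\label{WA}
For every $u$, $2\gamma^u\ge1-(d-1)\xi_1^u$.
\end{lem}

\begin{proof}
We may assume $\xi_1^u<1$. Take $\xi'\in(\xi_1^u,1)$ and write $\tau=\tau(0,nu)$. There are $N\le Cn^{1+(d-1)\xi'}$ edges within distance $n^{\xi'}$ of $[0,nu]$. With probability tending to one they contain all geodesics from $0$ to $nu$. Let $S$ be the sum over these edges of $I_e-\E I_e$, where $I_e$ is the indicator of $\{\tau_e>r+\eta_0\}$.

Obtain $\tau^{e}$ from $\tau$ by resampling $\tau_e$, conditioned to be at most $r+\eta_0$. Then
\[
\operatorname{Cov}(\tau,I_e)=\PP(\tau_e\le r+\eta_0)\,\E[(\tau-\tau^{e})I_e]\ge c\,\PP(e\text{ is heavy and lies on a geodesic}).
\]
By \eqref{heavy}, $\E[(\tau-g(nu))S]\ge cn$ for large $n$. Hoeffding's inequality gives $\PP(|S|>\sqrt N\log n)\le2e^{-2\log^2n}$. Hence $cn\le\sqrt N(\log n)\,\E|\tau-g(nu)|+o(1)$. Since $\E|\tau-g(nu)|\le2A(nu)+C$, the lemma follows on letting $\xi'\downarrow\xi_1^u$.
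\end{proof}

We now define $\mathcal U$. Put $\sigma(y)=\E|\tau(0,y)-\E\tau(0,y)|$. For rational $\alpha\in(0,1)$ and $M\in\mathbb N$, let $E_{\alpha,M}$ be the set of unit vectors $v$ with $A(mv)\le Mm^\alpha$ for all integers $m\ge1$. Define $E'_{\alpha,M}$ likewise with $\sigma$ in place of $A$. Let $\mathcal U$ consist of those $u$ that are density points of each of these countably many sets to which they belong. By Lebesgue's theorem, $\mathcal U$ has full measure.

If $u$ is a density point of $E$ and $p$ supports $u$, then
\begin{equation}\label{density}
\frac{\vol\{z\in p^\perp:\ |z|\le\theta,\ (u+z)/|u+z|\notin E\}}{\vol\{z\in p^\perp:\ |z|\le\theta\}}\to0\quad\text{as }\theta\to0,
\end{equation}
because $z\mapsto(u+z)/|u+z|$ is a local diffeomorphism onto the sphere.

\subsection{Cylinder construction}\label{cyl}
In this subsection $u\in\mathcal U$, the vector $p$ supports $u$, and \eqref{U} holds. We write $x=nu$, so that $Y(0,x)=\tau(0,x)-g(x)$. Let $\mathcal C(W)$ be the set of points within distance $W$ of $[0,x]$. For $0<\alpha<1$ put
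\[
\beta=\frac{\kappa\alpha}{\kappa-1+\alpha}\in(\alpha,1),\qquad m(W)=W^{\beta/\alpha}.
\]
Then $m=m(W)$ satisfies $m^\alpha=W^\kappa m^{1-\kappa}=W^\beta$, and $m/W\to\infty$ as $W\to\infty$.

\begin{lem}\label{connect}
Let $\alpha\in(\gamma^u,1)$ be rational. For all large $W$, if $|y'-y-\ell u|\le20W$ for some $\ell\in[m(W),10m(W)]$, then
\[
\|Y(y,y')^+\|_\psi+\E Y(y,y')^-\le CW^\beta .
\]
In particular, $\|Y(0,x)^+\|_\psi\le Cn^\alpha$ for large $n$.
\end{lem}

\begin{proof}
The direction $u$ belongs to some $E=E_{\alpha,M}$ and is a density point of it. Let $\ell>0$ and $z\in p^\perp$, with $|z|/\ell$ less than a small constant. Choose $\zeta$ uniformly in $\{\zeta\in p^\perp:|\zeta|\le|z|/\ell\}$ and write
\[
\ell u+z=y_++y_-,\qquad y_\pm=\tfrac\ell2\,(u+z/\ell\pm\zeta).
\]
By \eqref{density} with $\theta=2|z|/\ell$, each of $y_\pm$ has its direction in $E$ with probability greater than $1/2$. (For $z=0$ this is trivial.) Fix $\zeta$ for which both do. Then \eqref{basic} and \eqref{U} give
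\[
a(\ell u+z)\le C(1+\ell^\alpha+|z|^\kappa\ell^{1-\kappa}).
\]
This applies equally to $t(\ell u+z)$ for $0<t\le1$. So Lemma~\ref{tail} applies to $\ell u+z$ with $b=C(\ell^\alpha+|z|^\kappa\ell^{1-\kappa})$. The vector $y'-y$ has this form with $\ell$ comparable to $m(W)$ and $|z|\le CW$, which gives $b\le CW^\beta$. The negative part is bounded by \eqref{basic}.
\end{proof}

\subsubsection{Upper bound on $\gamma^u$}

\begin{prop}\label{gamma}
$\gamma^u\le(\kappa\xi_1^u-\kappa+1)^+$.
\end{prop}

\begin{proof}
Suppose not, and write $\gamma=\gamma^u$. Then $\gamma>0$, and we can choose $\xi'$ with $\xi_1^u<\xi'<(\kappa-1+\gamma)/\kappa$. At $\alpha=\gamma$ we have $\beta\xi'<\gamma$. So we can fix $0<\varepsilon<\xi'-\xi_1^u$, and then a rational $\alpha\in(\gamma,1)$, such that
\begin{equation}\label{choice}
\beta\xi'+\varepsilon<\gamma\qquad\text{and}\qquad\alpha-\varepsilon/2<\gamma .
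\end{equation}
Put $W=n^{\xi'}$, $m=m(W)$ and $\Delta=\Delta(n)=n^\varepsilon W^\beta$. Then $W=o(m)$ and $m=o(n)$. Choose $z\in\Z^d$ with $|z|\le5W$, at distance at least $3W$ from the line $\R u$.

By Markov's inequality, Lemma~\ref{connect} and a union bound, the following hold outside an event of probability $O(n^{-\varepsilon})$.
\begin{enumerate}
\item[(i)] All geodesics from $0$ to $x$, from $z$ to $x+z$, and from $0$ to $2x$ stay within distance $W$ of the respective segments.
\item[(ii)] $Y(y,y')\le\Delta$ whenever $|y|,|y'|\le3n$ and $|y'-y-mu|\le20W$.
\item[(iii)] $Y(0,2mu)$, $Y(x-2mu,x)$ and $Y(x-2mu,x+2mu)$ are all at least $-\Delta$.
\end{enumerate}

\emph{Random fluctuations.} Assume (i)--(iii). A geodesic from $0$ to $x$ visits a vertex $y_1$ within $2W$ of $mu$, and later a vertex $y_2$ within $2W$ of $x-mu$. We have $Y(0,y_1)\ge Y(0,2mu)-Y(y_1,2mu)\ge-2\Delta$, and in the same way $Y(y_2,x)\ge-2\Delta$. Therefore
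\[
Y(z,x+z)\le Y(z,y_1)+Y(y_1,y_2)+Y(y_2,x+z)\le Y(0,x)+6\Delta .
\]
Let $X$ be the passage time from $0$ to $x$ inside $\mathcal C(W)$, and $X'$ its translate by $z$. They are i.i.d., and on (i) they equal the unrestricted times. Thus $\PP(X'>X+6\Delta)=O(n^{-\varepsilon})$, and by symmetry $\PP(|X-X'|>6\Delta)=O(n^{-\varepsilon})$. Conditioning on $X'$, we find a number $\theta(n)$ with
\begin{equation}\label{center}
\PP\bigl(|Y(0,nu)-\theta(n)|>6\Delta(n)\bigr)=O(n^{-\varepsilon}).
\end{equation}

\emph{Nonrandom fluctuations.} Assume (i)--(iii) again. A geodesic from $0$ to $2x$ visits $y_3$ within $2W$ of $x-mu$, and later $y_4$ within $2W$ of $x+mu$. Now $Y(y_3,y_4)\ge Y(x-2mu,x+2mu)-2\Delta\ge-3\Delta$, so
\[
Y(0,x)+Y(x,2x)\le Y(0,y_3)+2\Delta+Y(y_4,2x)\le Y(0,2x)+5\Delta .
\]
Apply \eqref{center} to the two terms on the left and to $Y(0,2x)$. This gives $2\theta(n)\le\theta(2n)+C\Delta(n)$ for all large $n$. By (F2) and \eqref{center}, $\theta(n)/n\to0$. Iterating, and using $\beta\xi'+\varepsilon<1$,
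\[
\theta(n)\le C\sum_{j\ge0}2^{-j}\Delta(2^jn)\le C\Delta(n).
\]

Finally, \eqref{center}, Cauchy--Schwarz and Lemma~\ref{connect} give
\[
A(nu)\le C\Delta(n)+Cn^{-\varepsilon/2}\|Y(0,x)^+\|_2\le Cn^{\beta\xi'+\varepsilon}+Cn^{\alpha-\varepsilon/2}.
\]
By \eqref{choice}, this contradicts the definition of $\gamma$.
\end{proof}

\subsubsection{Higher moments}

\begin{prop}\label{moments}
For $1\le q<\infty$, $\chi_q^u\le(\kappa\xi_q^u-\kappa+1)^+$.
\end{prop}

\begin{proof}
Since $\chi_q^u\le1$, we may assume that the right side is less than $1$. Let $\alpha<1$ be a rational number exceeding it. By Proposition~\ref{gamma}, $\alpha>\gamma^u$. So Lemma~\ref{connect} bounds $Y(0,x)^+$, and it remains to bound $Y(0,x)^-$. Put $W_1=n^{\alpha/\beta}$. Since $\xi_q^u<\alpha/\beta$, we have $\|D(0,x)\|_q\le CW_1$.

For $W\ge W_1$, let $\Gamma(W)$ be the largest \emph{gain} $p\cdot(y'-y)-\tau(\pi)$ of a self-avoiding path $\pi$ in $\mathcal C(W)$, where $y$ and $y'$ are its first and last vertices. With $m=m(W)\ge n$, the triangle inequality gives
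\[
\Gamma(W)\le Y(-mu,2mu)^-+\max_yY(-mu,y)^++\max_{y'}Y(y',2mu)^+ ,
\]
the maxima being over the vertices of $\mathcal C(W)$. By Lemma~\ref{connect} and Markov's inequality, $\PP(\Gamma(W)>\lambda)\le1/2$ for $\lambda=CW^\beta\log W$.

One edge adds at most $|p|$ to the gain. So a path with gain above $k(\lambda+|p|)$ contains $k$ edge-disjoint subpaths, each with gain above $\lambda$. By (F3) this has probability at most $2^{-k}$. Hence $\|\Gamma(W)\|_\psi\le CW^\beta\log W$.

Fix $\beta'\in(\beta,1)$. The variable $Z=\sum_{j\ge0}\Gamma(2^jW_1)/(2^jW_1)^{\beta'}$ has $\|Z\|_\psi\le C$, and
\[
Y(0,x)^-\le Z\,\bigl(2\max\{D(0,x),W_1\}\bigr)^{\beta'} .
\]
H\"older's inequality gives $\|Y(0,x)^-\|_q\le C\|Z\|_{q/(1-\beta')}W_1^{\beta'}\le Cn^{\alpha\beta'/\beta}$. Letting $\beta'\downarrow\beta$, we get $\chi_q^u\le\alpha$.
\end{proof}

\subsubsection{Lower bound on $\xi_a^u$}
The next argument is modeled on Chatterjee's treatment of the case $\chi=0$ in \cite{Cha}.

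\begin{prop}\label{diff}
$\xi_a^u\ge1-1/\kappa$.
\end{prop}

\begin{proof}
Otherwise choose $\xi_a^u<\xi''<\xi'<1-1/\kappa$ and a rational $\alpha\in(0,\xi'-\xi'')$. By Proposition~\ref{gamma}, $\gamma^u=0<\alpha$. Let $y=x/2+z$, where $z\perp u$ and $|z|=4n^{\xi'}$. Let $y'=y+Kn^\alpha u$, with $K$ a constant to be chosen. Apply Lemma~\ref{connect} with $m(W)=n/4$; this $W$ is much larger than $n^{\xi'}$. For large $n$ it bounds $\E Y(0,y)^+$, $\E Y(y',x)^+$ and $\E Y(0,x)^-$ by $C_2n^\alpha$, where $C_2$ does not depend on $K$.

Fix a shortest lattice path from $[y]$ to $[y']$. It is disjoint from $\mathcal C(n^{\xi'})$. Let $F$ be the event that all its weights are at most $r+c_1$. Then $\PP(F)\ge e^{-CKn^\alpha}$. Since $g(u)\ge(r+2c_1)|u|_1$, on $F$ we have $Y(y,y')\le-c_1Kn^\alpha+C$.

Given $F$, each of the following has probability at least $3/4$:
\begin{itemize}
\item $Y(0,y)+Y(y',x)\le8C_2n^\alpha$, by the inequalities of Markov and Harris;
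\item every path from $0$ to $[x]$ in $\mathcal C(n^{\xi'})$ has time at least $g(x)-4C_2n^\alpha$, by Markov's inequality and independence.
\end{itemize}
With $K=13C_2/c_1$, these events and $F$ force $D(0,x)>n^{\xi'}$. Thus
\[
\tfrac12e^{-Cn^\alpha}\le\PP(D(0,x)>n^{\xi'})\le2e^{-n^{\xi'-\xi''}}
\]
for large $n$, which is impossible.
\end{proof}

\subsection{Skeleton construction}\label{skel}
In this subsection $x\in\R^d\setminus\{0\}$, $n=g(x)$, the vector $p$ supports $x$, and $1\le Q\le n$. The set
\[
B=\{z:\ g(x+z)+g(x-z)\le2n+Q\}
\]
is convex and symmetric. It contains $x$ and $\{g\le Q/2\}$. It lies in $\{g\le3n/2\}$, because $2g(z)\le g(x+z)+g(x-z)$. So it is the unit ball of a norm $|\cdot|_B$, and
\begin{equation}\label{norms}
|x|_B\le1,\qquad \tfrac12Q|y|_B\le g(y)\le\tfrac32n|y|_B .
\end{equation}
For $p'\in\mathcal P$ and $z\in B$ we have $\rho_{p'}(x+z)+\rho_{p'}(x-z)\le2\rho_{p'}(x)+Q$. Hence
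\begin{equation}\label{cheap}
\rho_{p'}\le2\rho_{p'}(x)+Q\quad\text{and}\quad\rho_p\le Q\qquad\text{on }x+B .
\end{equation}
The following fact takes the place of a curvature estimate.

\begin{lem}\label{signs}
If $\sum_iv_i=Nx$ with $N>0$, then $\sum_i|v_i|_B\le d\bigl(N+\frac2Q\sum_i\rho_p(v_i)\bigr)$.
\end{lem}

\begin{proof}
Put $\Delta=\sum_i\rho_p(v_i)$ and $L=N+2\Delta/Q$. For any choice of signs, $z=\sum_i\pm v_i$ satisfies
\[
g(Nx+z)+g(Nx-z)\le2\sum_ig(v_i)=2Nn+2\Delta .
\]
Hence $g(Lx+z)+g(Lx-z)\le2Ln+2\Delta\le L(2n+Q)$, that is, $|z|_B\le L$. Auerbach's lemma provides linear functionals $f_1,\dots,f_d$ with $\max_k|f_k(v)|\le|v|_B\le\sum_k|f_k(v)|$. Taking the signs of the $f_k(v_i)$ shows that $\sum_i|f_k(v_i)|\le L$. Now sum over $k$.
\end{proof}

\subsubsection{The estimate at one scale}
Put $C_0=4+\sup_{g(y)\le1}A(y)$.

\begin{prop}\label{core}
Let $0<\alpha<1$. There are $\eta>0$ and $K\ge1$, depending only on $\alpha$, $d$ and $\mu$, with the following property. Suppose that $Kn^\alpha\le Q\le n$ and that
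\begin{enumerate}
\item[(H1)] $A(y)\le C_0(Q|y|_B^\alpha+1)+\rho_p(y)$ whenever $|y|_B\le1/4$;
\item[(H2)] for each $z\in B$, the set $z+\eta B$ contains a point $y$ with $\sigma(y)\le\eta Q$.
\end{enumerate}
Let $G$ be the maximum of $|y|_B$ over the vertices $y$ of all geodesics from $0$ to $x$. Then
\[
A(x)\le Q/2,\qquad\|\tau(0,x)-g(x)\|_\psi\le KQ,\qquad\|G\|_\psi\le K .
\]
\end{prop}

\begin{proof}
We choose a small $t\le1/(100d)$ and put $\delta=t^2$. We then choose $s\le\delta$, $\eta$ and $1/K$ in this order, each small in terms of the earlier ones. Constants $C$ do not depend on these parameters. By \eqref{norms}, a vector of bounded Euclidean length has $B$-norm at most $C/K$, which is negligible compared with $s$. All nets below are taken in $|\cdot|_B$.

\emph{Step 1: short forward moves are uniformly cheap.}
Let $0<\theta\le1/8$ and $v\in\theta(x+B)$. By (H1), \eqref{basic} and \eqref{cheap}, $a(\lambda v)\le CQ(\theta\lambda)^\alpha+C_0$ for $0<\lambda\le1$. Also $|v|^\alpha\le CQ\theta^\alpha$. Lemma~\ref{tail} gives
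\begin{equation}\label{forward}
\|Y(y,y+v)^+\|_\psi\le C(Q\theta^\alpha+1)\qquad\text{for all }y .
\end{equation}
Put $\Omega=\sup\{Y(y,y')^+:\ y\in4B,\ y'-y\in s(x+\frac14B)\}$. We claim that
\begin{equation}\label{chain}
\E\Omega\le C(Qs^\alpha+\log^2n)\log(1/s).
\end{equation}

Let $s_j=s2^{-j}$ for $0\le j\le j_*=\lceil\log_2n\rceil$. Fix an $(s_j/100)$-net of $5B$ with at most $Cs_j^{-d}$ points. Given $(y,y')$ as in the definition of $\Omega$, let $y_j$ and $y_j'$ be net points nearest to $y+s_jx/4$ and $y'-s_jx/4$. Then
\[
y_j-y_{j+1},\ \ y'_{j+1}-y'_j\in\tfrac{s_j}8(x+B),\qquad y'_0-y_0\in\tfrac s2(x+B).
\]
Apply the triangle inequality along $y,y_{j_*},\dots,y_0,y_0',\dots,y'_{j_*},y'$. By \eqref{forward}, the largest possible term at level $j$ has mean at most $C(Qs_j^\alpha+1)\log(1/s_j)$. The first and last steps have bounded Euclidean length and start in a ball of radius $Cn$, so their maximum has mean at most $C\log n$. Summing proves \eqref{chain}.

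\emph{Step 2: fast paths are unlikely.}
By (H2), $B$ has an $(s/100)$-net $\mathcal G\subset\Z^d$ with at most $Cs^{-d}$ points, all satisfying $\sigma(v)\le\eta Q$. For $v\in\mathcal G$ put $f(v)=\E Y(0,v)$, so that $f(v)\ge\rho_p(v)\ge0$. To each $y\in\Z^d$ with $|y|_B\le2t$, assign $v(y)\in\mathcal G$ with
\[
|v(y)-y-2sx|_B\le s/100 .
\]
Call a path $\pi$, possibly without edges, \emph{fast} if its displacement $y$ satisfies $|y|_B\le2t$ and
\[
\tau(\pi)-p\cdot y<f(v(y))-\delta Q .
\]
Let $F(z)$ be the event that a fast path starts in $z+B$. We claim that
\begin{equation}\label{fast}
\PP(F(z))\le\varepsilon_0:=(14^de)^{-2}\qquad\text{for all }z\in\R^d .
\end{equation}

To see this we extend a fast path to deterministic endpoints, a device from \cite{BSS14}. After a lattice translation, the path starts at some $y_0\in2B$. Fix an $(s/100)$-net $\mathcal N\subset\Z^d\cap4B$ of $3B$ with at most $Cs^{-d}$ points. Take $y_-\in\mathcal N$ nearest to $y_0-sx$, and write $v=v(y)$. Both $y_0-y_-$ and $(y_-+v)-(y_0+y)$ lie in $s(x+\frac14B)$. Hence
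\[
Y(y_-,y_-+v)<f(v)-\delta Q+2\Omega .
\]
So either $\Omega>\delta Q/4$, or $\tau(y_-,y_-+v)$ is at least $\delta Q/2$ below its mean for some $(y_-,v)\in\mathcal N\times\mathcal G$. By Markov's inequality,
\[
\PP(F(z))\le\frac{4\E\Omega}{\delta Q}+\frac{Cs^{-2d}\eta}{\delta}.
\]
Since $\log^2n\le CQ/K$, estimate \eqref{chain} and the order of our choices give \eqref{fast}. In particular a path without edges is not fast, for otherwise $F(0)$ would be certain.

\emph{Step 3: counting pieces.}
Cut a self-avoiding path from $0$ as follows. Its first piece is the shortest initial segment that is fast or has displacement of $B$-norm at least $t$. If there is no such segment, the piece is the whole path. Remove it and repeat. Each piece has at least one edge and stays within $B$-distance $2t$ of its starting point.

Let $\Lambda\ni0$ be a maximal $1$-separated set for $|\cdot|_B$. Label the start of the $i$th piece by a point $z_i\in\Lambda$ within distance $1$, with $z_1=0$. Consecutive labels are within distance $3$, so there are at most $7^{dJ}$ label sequences of length $J$. By (F3) and \eqref{fast}, the probability that some path has exactly $J$ pieces, more than half of them fast, is at most $7^{dJ}2^J\varepsilon_0^{J/2}\le e^{-J}$. So there is a random $J_0$ with $\|J_0\|_\psi\le C$ such that every path with $J\ge J_0$ pieces has at most $J/2$ fast ones.

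Now take $N\ge1$ and a geodesic from $0$ to $Nx$, with $J$ pieces. Deleting the last edge of the $i$th piece leaves a path that is not fast, whose displacement $y_i$ has $|y_i|_B<t$. Put $v_i=v(y_i)$, so that $|v_i|_B\le2t$. Since $|\sum_iy_i-Nx|\le CJ$, summing over the pieces gives
\begin{equation}\label{cost}
\sum_if(v_i)\le Y(0,Nx)+2\delta QJ .
\end{equation}
For the same reason, $w=(N+3sJ)x-\sum_iv_i$ lies in $sJ(x+B)$. Hence
\begin{equation}\label{w}
|w|_B\le2\delta J\qquad\text{and}\qquad\rho_p(w)\le\delta QJ .
\end{equation}
Suppose $J\ge J_0$. At least $J/2-1$ pieces are neither fast nor last. Their displacements have $B$-norm at least $t$, so for them $|v_i|_B\ge t/2$. Lemma~\ref{signs}, applied to $v_1,\dots,v_J,w$, gives
\[
\Bigl(\frac J2-1\Bigr)\frac t2\le d\Bigl(N+9\delta J+\frac{2Y(0,Nx)^+}Q\Bigr).
\]
Here $9d\delta\le t/10$. So for every geodesic from $0$ to $Nx$,
\begin{equation}\label{count}
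J\le J_0+\frac Ct\Bigl(N+\frac{Y(0,Nx)^+}Q\Bigr).
\end{equation}

\emph{Step 4: the tails.}
Take $N=1$, and recall that $Y(0,x)=\tau(0,x)-g(x)$. Splitting $x$ into eight equal steps, \eqref{forward} gives $\|Y(0,x)^+\|_\psi\le CQ$. So the right side of \eqref{count} has $\psi$-norm at most $C/t$. By \eqref{cost}, $Y(0,x)^-\le2\delta QJ$. Every vertex of the geodesic has $B$-norm at most $2tJ$. This proves the last two assertions for large $K$.

\emph{Step 5: the bound on $A(x)$.}
By (F2), $Y(0,Nx)/N\to0$ in probability as $N\to\infty$. So for some $N$ there is a configuration with $J_0\le N$ and $Y(0,Nx)\le\delta QN$. In it, $J\le CN/t$. Divide the identity $(N+3sJ)x=\sum_iv_i+w$ by $N+3sJ$. By \eqref{cost}, \eqref{w} and $\delta=t^2$, we obtain a deterministic representation
\[
x=\sum_v\lambda_vv+w',\qquad \lambda_v\ge0,
\]
over vectors $v\in\mathcal G\cap2tB$, with
\[
\sum_v\lambda_v\le C/t,\qquad\sum_v\lambda_vf(v)\le CtQ,\qquad|w'|_B\le Ct,\qquad\rho_p(w')\le CtQ .
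\]
By Carath\'eodory's theorem for the cone generated by the vectors $(v,1,f(v))\in\R^{d+2}$, we may assume that at most $d+2$ of the $\lambda_v$ are nonzero. The remainder $y_*=x-\sum_v\lfloor\lambda_v\rfloor v$ then has $|y_*|_B\le Ct\le1/4$ and $\rho_p(y_*)\le CtQ$. By (H1), $a(y_*)\le Ct^\alpha Q+C_0$. Also $a(v)\le f(v)+\eta Q$. The triangle inequality now gives
\[
A(x)=a(x)\le\sum_v\lfloor\lambda_v\rfloor a(v)+a(y_*)\le C(t^\alpha+\eta/t)Q+C_0 .
\]
With our choice of $t$, $\eta$ and $K$, this is at most $Q/2$.
\end{proof}

\subsubsection{Induction on the scale}
To check (H2) near a given direction, we compare $B$ with a cylinder.

\begin{lem}\label{shape}
Suppose that $p'$ supports $u$, that \eqref{L} holds for $(u,p')$, and that $\rho_{p'}(x)\le Q$. Put $W=n(Q/n)^{1/\kappa}$ and
\[
Z=\{mu+z:\ |m|\le n,\ z\perp p',\ |z|\le W\}.
\]
Then $B\subset CZ$. If \eqref{U} also holds and $Q/n$ is small enough, then $\vol B\ge c\vol Z$.
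\end{lem}

\begin{proof}
Write $y=mu+z$ with $z\perp p'$, and let $\varepsilon>0$ be small and fixed. If $m>0$ and $|z|\le\varepsilon m$, then $\rho_{p'}(y)\ge c|z|^\kappa m^{1-\kappa}$. Otherwise $\rho_{p'}(y)\ge c|z|$. This follows from convexity when $m>0$, and from $\rho_{p'}(y)\ge g(y)$ when $m\le0$. On $x+B$ we have $g\le3n$ and, by \eqref{cheap}, $\rho_{p'}\le3Q$. Since $Q\le W$, both cases give $|z|\le CW$. So $x+B\subset CZ$. In particular $x\in CZ$, and therefore $B\subset CZ$.

Now assume \eqref{U} and that $Q/n$ is small. The $u$-coordinate of $x$ is $(n-\rho_{p'}(x))/g(u)\ge cn$. For $z\perp p'$ with $|z|\le W$, \eqref{U} gives $\rho_{p'}(x\pm z)\le CQ$. Hence $g(x+z)+g(x-z)\le2n+CQ$, and $z/C\in B$ by convexity. The convex hull of these points and $x$ has volume at least $cnW^{d-1}$.
\end{proof}

Let $\bar\chi=\limsup_{|y|\to\infty}\log(1+\sigma(y))/\log|y|$. By (F2), $\bar\chi\le1/2$.

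\begin{prop}\label{induct}
Let $\alpha\in(0,1)$ be rational.
\begin{enumerate}
\item If $\alpha>\bar\chi$, then $\|\tau(0,x)-g(x)\|_\psi\le C(1+|x|)^\alpha$ for all $x$. Moreover $\xi_a^u\le(\alpha+\kappa-1)/\kappa$ for every $u$ satisfying \eqref{L}.
\item Let $u\in\mathcal U$ satisfy \eqref{U} and \eqref{L} with supporting vector $p'$, and let $\alpha>\chi_1^u$. Then $\chi_a^u\le\alpha$ and $\xi_a^u\le(\alpha+\kappa-1)/\kappa$. Moreover $A(y)\le C(1+|y|)^\alpha+\rho_{p'}(y)$ for all $y$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\phi=0$ in case (1) and $\phi=\rho_{p'}$ in case (2). We first check the hypotheses of Proposition~\ref{core} for pairs $(x,Q)$ with $\phi(x)\le Q$.

\emph{Condition \textup{(H2)} holds when $Q/n^\alpha$ and $n/Q$ are both large.}
In case (1), $\sigma\le Cn^\alpha$ on all of $B$. In case (2), $u$ is a density point of some $E'=E'_{\alpha,M}$. We have $\sigma(y)\le Cn^\alpha\le\eta Q$ for those $y\in2B$ whose direction is in $E'\cup(-E')$. The proportion of $CZ$ occupied by points with other directions tends to $0$ as $W/n=(Q/n)^{1/\kappa}\to0$. Indeed, the cross-sections with $|m|<\varepsilon n$ occupy a proportion $O(\varepsilon)$, and \eqref{density} applies to the others. By Lemma~\ref{shape}, each set $z+\eta B$ with $z\in B$ lies in $CZ$ and occupies a proportion at least $c\eta^d$ of it. So it contains a suitable point.

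\emph{Condition \textup{(H1)} holds if $Q\ge Mn^\alpha$ and}
\begin{equation}\label{claim}
A(y)\le Mg(y)^\alpha+\phi(y)
\end{equation}
\emph{for $1\le g(y)<n/2$.}
In case (2), \eqref{cheap} shows that the linear function $y\mapsto(p-p')\cdot y=\rho_{p'}(y)-\rho_p(y)$ takes values in $[-Q,3Q]$ on $x+B$. Comparing $x+z$ with $x-z$, we see that its absolute value is at most $2Q$ on $B$. So in both cases $\phi(y)\le\rho_p(y)+2Q|y|_B$. If $|y|_B\le1/4$, then \eqref{norms} gives $g(y)<n/2$ and $Mg(y)^\alpha\le2Q|y|_B^\alpha$. With the definition of $C_0$, this proves (H1).

\emph{For some $M$, \eqref{claim} holds whenever $g(y)\ge1$.}
Suppose not. For each $M$ choose a counterexample $x$ such that $n=g(x)\ge1$ is less than twice the infimum of $g$ over counterexamples. Put $Q=Mn^\alpha+\phi(x)$. Then $Q<A(x)\le Cn^{2/3}$. So $n$, $Q/n^\alpha$ and $n/Q$ all tend to infinity with $M$. For large $M$, both (H1) and (H2) hold, and Proposition~\ref{core} gives $A(x)\le Q/2$. This is a contradiction.

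\emph{Conclusion.}
Fix a large $M$ for which \eqref{claim} holds. Let $x$ be any long vector in case (1), and a large positive multiple of $u$ in case (2). Then $\phi(x)=0$, and Proposition~\ref{core} applies with $Q=Mn^\alpha$. This gives the bounds on the passage time.

For the wandering, let $x$ be a large positive multiple of $u$. Let $D'$ be the largest distance from the line $\R u$ of a vertex on a geodesic from $0$ to $x$. Proposition~\ref{core} and Lemma~\ref{shape} give
\[
\|D'\|_\psi\le CW\le Cn^{(\alpha+\kappa-1)/\kappa}.
\]
Let $\ell\ge1$, and suppose that $D'\le\ell$ but $D(0,x)>C\ell$ with $C$ large. Then some geodesic goes far beyond one end of the segment, say the end $0$. It must later recross the hyperplane $u^\perp$, and it does so within distance $\ell+1$ of $0$. By \eqref{length}, this has probability at most $Ce^{-c\ell}$. Hence $\|D(0,x)\|_\psi\le CW$.
\end{proof}

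\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{T4}]
Part (1) consists of Propositions~\ref{moments} and~\ref{diff}. For part (2), let $\alpha\downarrow\chi_1^u$ in Proposition~\ref{induct}(2). This shows that all the fluctuation exponents equal $\chi^u:=\chi_1^u$, and that $\kappa\xi_a^u-\kappa+1\le\chi^u$. If $\chi^u=0$, the reverse inequality is Proposition~\ref{diff}. If $\chi^u>0$, part (1) gives
\[
\chi^u\le\kappa\xi_1^u-\kappa+1\le\kappa\xi_a^u-\kappa+1\le\chi^u ,
\]
so equality holds throughout. For $y$ as in \eqref{dirAlex}, \eqref{U} gives $\rho_p(y)=O(n^\alpha)$. The last bound of Proposition~\ref{induct}(2), used with a rational exponent in $(\chi^u,\alpha]$, then gives $-C\le\E\tau(0,y)-g(y)\le A(y)=O(n^\alpha)$.
\end{proof}

Two remarks on the case $\kappa=2$ are needed. By Alexandrov's theorem, the convex function $g$ has a second-order expansion at almost every point. By homogeneity, almost every $u$ has a unique supporting vector and satisfies \eqref{U} with $\kappa=2$. Next, let $u_0$ minimize $g$ on the unit sphere. Then $g(y)\ge g(u_0)|y|$, so $u_0$ satisfies \eqref{L} with $\kappa=2$ and $p=g(u_0)u_0$. Proposition~\ref{induct}(1) gives
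\begin{equation}\label{u0}
\gamma^{u_0}\le\bar\chi\qquad\text{and}\qquad\xi_a^{u_0}\le(1+\bar\chi)/2 .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{C1}]
By Lemma~\ref{WA} and Proposition~\ref{gamma}, almost every $u$ satisfies
\[
1-(d-1)\xi_1^u\le2(2\xi_1^u-1)^+ .
\]
This gives the bounds on $\xi_1^u$. If $d=2$, Lemma~\ref{WA} and \eqref{u0} give $2\bar\chi\ge(1-\bar\chi)/2$, so $\bar\chi\ge1/5$. Now use $\Var\tau(0,x)\ge\sigma(x)^2$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
For almost every $u$, Theorem~\ref{T4}(1) with $\kappa=2$ gives $\chi_q^u\le(2\xi_q^u-1)^+$ and $\xi_a^u\ge1/2$. If $d\le3$, Corollary~\ref{C1} also gives $\xi_q^u\ge1/2$. This proves Theorem~\ref{T1}.

Theorem~\ref{T2} is Theorem~\ref{T4}(2) with $\kappa=2$, apart from its last assertion when $\chi^u=0$ and $d\le3$. In that case $1/2\le\xi_1^u\le\xi_a^u=1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
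The upper limit in the statement lies between $\bar\chi$ and $\chi_a$, and $\chi_a\le\bar\chi$ by Proposition~\ref{induct}(1). This proves the first assertion.

Under the hypotheses of the second, $\bar\chi=\chi_a=\chi_2^u=\chi$ and $\xi_1^u=\xi$ for every $u$. By \eqref{u0}, $2\xi-1\le\chi$. The inequality $\|X\|_2\le\|X\|_1^{1/3}\|X\|_4^{2/3}$ gives $\chi\le(\chi_1^u+2\chi_a)/3$, so $\chi_1^u=\chi$. Theorem~\ref{T1} with $q=1$ now gives $\chi\le2\xi-1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale97} K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} \textbf{25} (1997), 30--55.

\bibitem{Ale20} K. S. Alexander, Uniform fluctuation and wandering bounds in first passage percolation. arXiv:2011.07223.

\bibitem{AB1} S. Armstrong and A. Bou-Rabee, Fluctuation bounds for rotationally invariant first-passage percolation. arXiv:2610.42124.

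\bibitem{AB2} S. Armstrong and A. Bou-Rabee, Curvature and variance in lattice first-passage percolation. Preprint (2026), \texttt{github.com/nitromannitol/FPP-variance}. Cited as described in \cite{AB1}.

\bibitem{AGH} R. Arratia, S. Garibaldi and A. W. Hales, The van den Berg--Kesten--Reimer operator and inequality for infinite spaces. \emph{Bernoulli} \textbf{24} (2018), 433--448.

\bibitem{AD13} A. Auffinger and M. Damron, The scaling relation $\chi=2\xi-1$ for directed polymers in a random environment. \emph{ALEA} \textbf{10} (2013), 857--880.

\bibitem{AD} A. Auffinger and M. Damron, A simplified proof of the relation between scaling exponents in first-passage percolation. \emph{Ann. Probab.} \textbf{42} (2014), 1197--1211.

\bibitem{ADH15} A. Auffinger, M. Damron and J. Hanson, Rate of convergence of the mean for sub-additive ergodic sequences. \emph{Adv. Math.} \textbf{285} (2015), 138--181.

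\bibitem{ADH} A. Auffinger, M. Damron and J. Hanson, \emph{50 Years of First-Passage Percolation}. University Lecture Series 68, Amer. Math. Soc., 2017.

\bibitem{BSS14} R. Basu, V. Sidoravicius and A. Sly, Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.

\bibitem{BSS23} R. Basu, V. Sidoravicius and A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations. arXiv:2312.14143.

\bibitem{BK} J. van den Berg and H. Kesten, Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} \textbf{22} (1985), 556--569.

\bibitem{Cha} S. Chatterjee, The universal relation between scaling exponents in first-passage percolation. \emph{Ann. of Math. (2)} \textbf{177} (2013), 663--697.

\bibitem{DEP} B. Dembin, D. Elboim and R. Peled, On the influence of edges in first-passage percolation on $\Z^d$. arXiv:2307.01162.

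\bibitem{Joh} K. Johansson, Transversal fluctuations for increasing subsequences on the plane. \emph{Probab. Theory Related Fields} \textbf{116} (2000), 445--456.

\bibitem{Kes86} H. Kesten, Aspects of first passage percolation. In \emph{\'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIV}, Lecture Notes in Math. 1180, Springer, 1986, 125--264.

\bibitem{Kes93} H. Kesten, On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} \textbf{3} (1993), 296--338.

\bibitem{LNP} C. Licea, C. M. Newman and M. S. T. Piza, Superdiffusivity in first-passage percolation. \emph{Probab. Theory Related Fields} \textbf{106} (1996), 559--591.

\bibitem{NP} C. M. Newman and M. S. T. Piza, Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} \textbf{23} (1995), 977--1005.

\bibitem{OAI} OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint (2026), \texttt{github.com/openai/math}.

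\bibitem{WA} J. Wehr and M. Aizenman, Fluctuations of extensive functions of quenched random couplings. \emph{J. Stat. Phys.} \textbf{60} (1990), 287--306.

\bibitem{Wut} M. V. W\"uthrich, Scaling identity for crossing Brownian motion in a Poissonian potential. \emph{Probab. Theory Related Fields} \textbf{112} (1998), 299--319.

\end{thebibliography}

\end{document}
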